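\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb,mathrsfs,enumerate}
\usepackage{hyperref}

\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{introtheorem}{Theorem}[section]
\newtheorem{introconjecture}[introtheorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[subsubsection]{Definition}

\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbD}{\mathbb{D}}
\newcommand{\sS}{\mathscr{S}}
\newcommand{\sG}{\mathscr{G}}
\newcommand{\sH}{\mathscr{H}}
\newcommand{\sT}{\mathscr{T}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calZ}{\mathcal{Z}}
\newcommand{\Sat}{\dot{\mathcal{S}}}
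\newcommand{\pIsog}{p\text{-}\mathrm{Isog}}
\newcommand{\Frob}{\mathrm{Frob}}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\RZ}{\mathrm{RZ}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\rig}{\mathrm{rig}}
\newcommand{\red}{\mathrm{red}}
\DeclareMathOperator{\defect}{def}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\gr}{gr}

\begin{document}

\title{Eichler--Shimura Relations via Eisenstein Cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of the Eichler--Shimura relation, as an identity of algebraic cycles, for all Shimura varieties of Hodge type at odd primes of hyperspecial level. The proof intersects the components of a Rapoport--Zink space with cycles defined by flags of $p$-divisible groups. The only intersection number that has to be examined is supported at a single point.
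\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

On the reduction of a modular curve at a good prime $p$, Frobenius satisfies the equation
\[
x^2-T_px+p\langle p\rangle=0
\]
of Eichler and Shimura. Blasius and Rogawski \cite{BR} proposed such an equation for every Shimura variety.

Fix a Shimura datum $(G,X)$ with reflex field $E$, a prime $p>2$, and a level $K=K_pK^p$ with $K_p$ hyperspecial and $K^p$ sufficiently small. Let $v\mid p$ be a place of $E$, with residue field $\kappa$ of order $q=p^n$. The Hecke polynomial $H_{G,X}(x)$, recalled in Section \ref{sec:poly}, has coefficients in the spherical Hecke algebra $\calH=\calH(G(\bbQ_p)//K_p,\bbQ)$.

\begin{introconjecture}\label{conj}
For $\ell\ne p$, the geometric Frobenius at $v$, acting on $H^i_{\text{\'et}}(\Sh_K(G,X)_{\bar E},\bbQ_\ell)$, is a root of $H_{G,X}$.
\end{introconjecture}

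Lee \cite{Lee} proved this for data of Hodge type in two situations: for Hilbert--Blumenthal varieties at inert primes, and when every unramified Newton class is Hodge--Newton decomposable for the centralizer of its Newton point. Our proof needs neither assumption.

\begin{introtheorem}\label{thm:main}
Conjecture \ref{conj} holds for every $(G,X)$ of Hodge type.
\end{introtheorem}

As in \cite{FC} and \cite{Lee}, this follows from an identity of cycles. Let $\bbQ[\pIsog\otimes\kappa]$ be the ring of top-dimensional cycles on the special fiber of the space of $p$-quasi-isogenies. It contains the Frobenius section $\Frob$, and reduction of Hecke correspondences gives a homomorphism $h:\calH\to\bbQ[\pIsog\otimes\kappa]$.

\begin{introtheorem}\label{thm:cycles}
Let $(G,X)$ be of Hodge type. Then $\Frob$ is central in $\bbQ[\pIsog\otimes\kappa]$, and, with coefficients mapped by $h$,
\[
H_{G,X}(\Frob)=0 .
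\]
\end{introtheorem}

These statements contain Theorems 1.2 and 1.3 of \cite{Lee}.

\subsection*{Previously known results}
Faltings--Chai \cite{FC}, Wedhorn \cite{Wed}, B\"ultel \cite{Bul} and Moonen \cite{Moo} work on the $\mu$-ordinary locus. This proves the relation when that locus is dense in the space of isogenies. B\"ultel--Wedhorn \cite{BW}, Koskivirta \cite{Kos} and Li \cite{Li} treat certain unitary and spinor groups by describing the basic locus. Lee's proof uses parabolic reduction for the cohomology of Rapoport--Zink spaces, Igusa varieties, and the intersection matrices computed by Xiao--Zhu \cite{XZ} and Tian--Xiao \cite{TX}. The two assumptions come from this last input.

On cohomology the relation is now known for all data of Hodge type. Wu \cite{Wu} obtained it, with compact supports, by proving the $S=T$ conjecture of \cite{XZ}. Daniels--van Hoften--Kim--Zhang \cite{DHKZ,DHKZ2} and van den Hove \cite{vdH} use Igusa stacks and the spectral action, following Koshikawa's local argument \cite{Ksh}. They also reach Iwahori level, integral coefficients and abelian type, which we do not consider. All of these proofs rest on the geometric Satake equivalence of Fargues--Scholze. We are not aware of an earlier proof of Theorem \ref{thm:cycles} in this generality.

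\subsection*{Method of proof}
We keep the outline of \cite{Lee}, which extends an idea of \cite{Kos}. The polynomial $H_{G,X}$ is a product of factors $H_{[b]}$, one for each Newton stratum, and each factor should remove the components lying over its own stratum. A dimension count leaves only the unramified classes $[b]$. By restricting to a general fiber of the source map, we reduce to the following local statement.

\begin{introtheorem}\label{thm:local}
Let $\RZ$ be the Rapoport--Zink space of a point whose class $[b]$ is unramified, and let $r=\dim\RZ^\red$. Then $H_{[b]}(\Frob)$ annihilates the $r$-cycles on $\RZ^\red$.
\end{introtheorem}

The new part of this paper is the proof of Theorem \ref{thm:local}. Through each torus-fixed point $p^\nu$ of $\RZ^\red$ we construct a flat closed formal subscheme $\calE_\nu\subset\RZ$ of codimension $r$, which we call an Eisenstein cycle. It has two properties.
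\begin{enumerate}
\item The Tate modules on $\calE_\nu$ carry a flag. The Iwasawa decomposition then shows that $\calH$ acts on the $\calE_\nu$ through the Satake transform. Frobenius permutes them. So every cycle in the image of $H_{[b]}(\Frob)$ has intersection number zero with every $\calE_\nu$.
\item The reduction of $\calE_\nu$ lies on one side of $p^\nu$. Any nonzero $r$-cycle can be translated so that it lies on the other side and exactly one of its components passes through $p^\nu$. Its intersection number with $\calE_\nu$ is then nonzero.
\end{enumerate}

The inputs are the construction of integral models and Rapoport--Zink spaces, two dimension formulas, the classical theory of $p$-divisible groups, and the intersection theory of \cite{Ful}. We use no perfectoid spaces, geometric Satake, Igusa varieties or cohomology of Rapoport--Zink spaces. The $\mu$-ordinary stratum needs no separate argument, and no result of \cite{Lee} is assumed.

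Several ingredients have precedents. The definition of $\calE_\nu$ imitates the compactified spaces of flags in the theory of geometric Eisenstein series \cite{Lau,BG}. It is also related to Mantovan's parabolic Rapoport--Zink spaces \cite{Man} and to the special cycles of Kudla--Rapoport \cite{KR}. Property (2) is modeled on the intersection of opposite semi-infinite orbits in \cite{MV}. Lemma \ref{lem:lang} is essentially known \cite{GHKR,HV,XZ}. Hecke operators on coherent sheaves over Rapoport--Zink spaces appear in \cite{LRZ}.

\subsection*{Structure of article}
Section \ref{sec:poly} factors the Hecke polynomial. Section \ref{sec:adlv} finds the translation needed in (2). Section \ref{sec:isog} recalls $\pIsog$ and Rapoport--Zink spaces. Section \ref{sec:hecke} constructs the Eisenstein cycles and proves Theorem \ref{thm:local}, and Section \ref{sec:proof} deduces the other two theorems. The appendix checks that intersection numbers on a formal scheme have their usual properties.

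\section{The Hecke Polynomial $H_{G,X}(x)$}\label{sec:poly}

\subsection{Preliminaries and definition}
Let $k=\bar\kappa$, $W=W(k)$ and $L=W[1/p]$, with Frobenius $\sigma$. We also write $G$ for the reductive model over $\bbZ_p$ with $G(\bbZ_p)=K_p$. Choose opposite Borel subgroups $B=TU$ and $B^-=TU^-$ over $\bbZ_p$. Let $\Omega$ be the absolute Weyl group and $\rho$ the half-sum of the positive roots.

Let $\mu\in X_*(T)$ be the dominant Hodge cocharacter, which is minuscule. Let $\mu^*$ be the dominant conjugate of $\mu^{-1}$, and put $\upsilon=\sigma(\mu^*)$. The Shimura variety has dimension $d=2\langle\rho,\mu\rangle$. Let $r_{\mu^*}$ be the representation of $\hat G\rtimes\langle\sigma^n\rangle$ that is irreducible of highest weight $\mu^*$ on $\hat G$, with $\sigma^n$ fixing a highest weight vector. Then
\[
H_{G,X}(x)=\det\bigl(x-q^{d/2}\,r_{\mu^*}((\hat g\sigma)^n)\bigr).
\]
The coefficients are restricted to $\hat T\sigma$ and viewed in $\calH\otimes\mathbb C\cong\mathbb C[X_*(T)^\sigma]^{\Omega^\sigma}$ by the Satake isomorphism. This is the normalization of \cite{Lee}.

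We use the twisted Satake homomorphism $\Sat:\calH\hookrightarrow\bbQ[X_*(T)^\sigma]$ given by
\[
\Sat(f)=\sum_\delta c_f(\delta)e^\delta,\qquad
c_f(\delta)=\sum_{gK_p\subset U^-(\bbQ_p)p^\delta K_p}f(g).
\]
The substitution $e^\delta\mapsto p^{\langle\rho,\delta\rangle}e^\delta$ turns it into the Satake isomorphism.

\subsection{Factors of $H_{G,X}(x)$}
For $\lambda\in X_*(T)$, let $m=m(\lambda)$ be the size of its $\sigma^n$-orbit, and put $\tilde\lambda=\sum_{j=0}^{nm-1}\sigma^j\lambda$. Let $B(G,\upsilon)$ be the finite set of $\sigma$-conjugacy classes in $G(L)$ that meet $G(W)p^\upsilon G(W)$.

\begin{lemma}\label{lem:factor}
We have $H_{G,X}=\prod_{[b]\in B(G,\upsilon)}H_{[b]}$ in $\calH[x]$, where
\begin{equation}\label{eq:factor}
\Sat(H_{[b]})=\prod_\lambda\bigl(x^{m}-q^{m\langle\rho,\mu-\lambda\rangle}e^{\tilde\lambda}\bigr)
\end{equation}
and $\lambda$ runs over the $\sigma^n$-orbits in $\{\lambda\in\Omega\upsilon:p^\lambda\in[b]\}$.
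\end{lemma}

\begin{proof}
This is the calculation of \cite[\S2]{Wed}. The weight spaces of $r_{\mu^*}$ are lines indexed by $\lambda\in\Omega\mu^*$, and $(\hat t\sigma)^n$ permutes them. The element $\sigma^{nm}$ acts trivially on the line of $\lambda$, because it fixes the Tits lift of the shortest $w$ with $w\mu^*=\lambda$. So $(\hat t\sigma)^{nm}$ acts on this line by $\tilde\lambda(\hat t)$, and the orbit of $\lambda$ contributes $x^m-q^{md/2}e^{\tilde\lambda}$ to the determinant. This factor is unchanged by $\lambda\mapsto\sigma\lambda$, so we may index by $\Omega\upsilon$ instead.

The class $[p^\lambda]$ is unchanged by $\sigma$ and by $\Omega^\sigma$. Hence the product of the factors with $p^\lambda\in[b]$ is $\Omega^\sigma$-invariant, and defines $H_{[b]}\in(\calH\otimes\mathbb C)[x]$. Twisting gives \eqref{eq:factor}. The exponents there are integers, so $H_{[b]}\in\calH[x]$.
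\end{proof}

\section{Affine Deligne--Lusztig varieties}\label{sec:adlv}

\subsection{Unramified $\sigma$-conjugacy classes}
For $[b]\in B(G,\upsilon)$, consider
\[
X_\upsilon(b)=\{g\in G(L)/G(W):g^{-1}b\sigma(g)\in G(W)p^\upsilon G(W)\},
\]
a closed subscheme of the Witt vector affine Grassmannian \cite{Zhu}. Let $J_b$ be the $\sigma$-centralizer of $b$, so that $J_b(\bbQ_p)$ acts on $X_\upsilon(b)$. Put $\defect(b)=\operatorname{rk}_{\bbQ_p}G-\operatorname{rk}_{\bbQ_p}J_b$, and call $[b]$ \emph{unramified} if $\defect(b)=0$. Write $\bar\tau$ for the average of the $\sigma$-orbit of a cocharacter $\tau$.

\begin{lemma}[{cf.\ \cite[\S4.2]{XZ}}]\label{lem:unr}
An unramified class contains an element $p^\tau$ with $\tau\in X_*(T)$ and $\bar\tau$ dominant.
\end{lemma}

\begin{proof}
Let $A\subset J_b$ be a maximal split torus, viewed in $G_L$. Its cocharacters satisfy $b\sigma(\xi)b^{-1}=\xi$. Choose one with the same centralizer as $A$, and $\sigma$-conjugate $b$ so that this $\xi$ is a dominant element of $X_*(T)$. Then $\sigma\xi$ is dominant and conjugate to $\xi$, so $\sigma\xi=\xi$. Thus $b$ centralizes $A$, and $A$ is a $\bbQ_p$-split subtorus of $T$. It has maximal rank, so its centralizer is $T$ and $b\in T(L)$. By Lang's theorem we may take $b=p^\tau$. Conjugating by $\Omega^\sigma$ makes $\bar\tau$ dominant.
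\end{proof}

For the rest of this section let $b=p^\tau$ with $\bar\tau$ dominant. For $\nu\in X_*(T)$ put
\[
\lambda(\nu)=\tau+\sigma\nu-\nu,\qquad
\calN=\{\nu:\lambda(\nu)\in\Omega\upsilon\}=\{\nu:p^\nu\in X_\upsilon(b)\}.
\]

\subsection{Semi-infinite orbits}
The affine Grassmannian is the disjoint union of the locally closed orbits $S_\nu=U(L)p^\nu G(W)/G(W)$. The closure of $S_\nu$ is the union of the $S_{\nu'}$ with $\nu-\nu'$ a sum of positive coroots \cite[\S2.2]{Zhu}.

\begin{lemma}\label{lem:lang}
If $X_\upsilon(b)\cap S_\nu$ is nonempty, then $\nu\in\calN$. Its irreducible components are pairwise disjoint, and $J_b(\bbQ_p)\cap U(L)$ permutes them transitively.
\end{lemma}

\begin{proof}
Translating by $p^{-\nu}$, we replace $(\tau,\nu)$ by $(\lambda,0)$, where $\lambda=\lambda(\nu)$. Note that $\bar\lambda=\bar\tau$. For $u\in U(L)$ put $\phi(u)=p^\lambda\sigma(u)p^{-\lambda}$ and $\mathcal L(u)=u^{-1}\phi(u)$. Since $\upsilon$ is minuscule, the Bruhat decomposition gives
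\[
G(W)p^\upsilon G(W)=\coprod_{\lambda'\in\Omega\upsilon}U(W)p^{\lambda'}G(W).
\]
Therefore $u\in X_\upsilon(p^\lambda)$ if and only if $\lambda\in\Omega\upsilon$ and $\mathcal L(u)\in Q:=U(W)\phi(U(W))$. This proves the first assertion.

We now pass to a finite-dimensional quotient. Choose $z\in X_*(T)_\bbQ$ with $\lambda+\sigma z-z=\bar\lambda$. For $j\geq0$ let $U_j$ be generated by the root elements $u_\alpha(a)$ with $\alpha>0$ and $\val(a)\ge\langle\alpha,z\rangle+j$. These are normal subgroups of $U_0$, and $\phi(U_j)\subset U_j$ because $\bar\lambda$ is dominant. We may subtract from $z$ any multiple of the sum of the positive coroots. So we may assume that $Q\subset U_0$ and that $U_0/U(W)$ contains two given components. Choose $j$ with $U_j\subset U(W)$, and put $N=U_0/U_j$.

Filter $U$ by the height of roots. The graded pieces of $U_j$ and $N$ are finitely generated $W$-modules on which $\phi$ is $\sigma$-linear. On such a module $\phi-1$ is surjective, with finite kernel if the length is finite. Hence $\mathcal L:N\to N$ is a finite \'etale $N^\phi$-torsor. Also $\mathcal L$ is surjective on $U_j$, so $N^\phi$ lifts to $U_0^\phi\subset J_b(\bbQ_p)\cap U(L)$.

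The image of $Q$ in $N$ is an orbit of a connected group, so it is irreducible and normal. Its inverse image under $\mathcal L$ therefore has disjoint irreducible components, permuted transitively by $N^\phi$. This inverse image is a torsor over $X_\upsilon(p^\lambda)\cap(U_0/U(W))$ under the connected group $U(W)/U_j$. The lemma follows.
\end{proof}

\subsection{An extremal point}\label{ss:theta}
Fix a closed embedding $G\subset\mathrm{GL}(\Lambda)$ over $\bbZ_p$. Let $\eta$ be the sum of the positive coroots, and let $\Lambda=\bigoplus_{i=-l}^{l}\Lambda_i$ be its weight decomposition. The stabilizer in $G$ of the flag $\Lambda_{\le i}=\bigoplus_{j\le i}\Lambda_j$ is $B^-$. Write $\pr_i$ and $\pr_{\le i}$ for the projections, and $\chi_i\in X^*(T)$ for the determinant of $\Lambda_{\le i}$.

For a lattice $M=a(\Lambda_{\le i}\otimes W)$ in $\Lambda_{\le i}\otimes L$, put $\ind M=\val\det a$. A larger lattice has smaller index. Define a function on the affine Grassmannian by
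\[
\theta(g)=\sum_{i=-l}^{l}\ind\pr_{\le i}(g\Lambda_W).
\]
The group $U$ acts unipotently on $\Lambda/\Lambda_{>i}$. So $\theta$ takes the constant value $\langle\chi,\nu\rangle$ on $S_\nu$, where $\chi=\sum_i\chi_i$. Let $\alpha$ be a positive root, and let $w$ run over the weights of $\Lambda_W$ with multiplicity. Their symmetry under the reflection in $\alpha$ gives
\[
\langle\chi,\alpha^\vee\rangle
=\sum_w\bigl(l+1-\langle w,\eta\rangle\bigr)\langle w,\alpha^\vee\rangle
=-\tfrac12\langle\alpha,\eta\rangle\sum_w\langle w,\alpha^\vee\rangle^2<0 .
\]
Hence
\begin{equation}\label{eq:boundary}
\theta>\theta(p^\nu)\quad\text{on }\overline{S_\nu}\smallsetminus S_\nu .
\end{equation}

\begin{proposition}\label{prop:extremal}
Let $Y_1,\dots,Y_a$ be distinct irreducible components of $X_\upsilon(b)$, with $a\geq1$. There are $u\in J_b(\bbQ_p)$ and $\nu\in\calN$ such that $\theta\ge\theta(p^\nu)$ on every $uY_j$, and exactly one $uY_j$ contains $p^\nu$.
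\end{proposition}

\begin{proof}
Let $S_{\nu_j}$ be the orbit containing the generic point of $Y_j$. Renumber so that $\theta(p^{\nu_1})$ is minimal, and put $\nu=\nu_1$. By Lemma \ref{lem:lang}, $\nu\in\calN$ and $p^\nu\in uY_1$ for some $u\in J_b(\bbQ_p)\cap U(L)$. Since $uY_j\subset\overline{S_{\nu_j}}$, the inequality follows from \eqref{eq:boundary}. If $p^\nu\in uY_j$, then \eqref{eq:boundary} and minimality force $\nu_j=\nu$. The disjointness in Lemma \ref{lem:lang} then gives $j=1$.
\end{proof}

\section{The moduli space $\pIsog$}\label{sec:isog}

\subsection{Integral models}
From now on $(G,X)$ is of Hodge type. We recall what we need from \cite[\S2.3]{Kis10}, \cite[\S1.3]{Kis17} and \cite[\S3.1]{HP}. The Shimura variety has a smooth model $\sS$ over $O_{E_v}$. It is finite over a Siegel moduli scheme, and so carries an abelian scheme $\calA$. Write $\sG_y=\calA_y[p^\infty]$.

Take $\Lambda$ to be the dual of the symplectic $\bbZ_p$-lattice. Then $\mu^{-1}$ has weights $0$ and $1$ on $\Lambda$, and $G\subset\mathrm{GL}(\Lambda)$ is the stabilizer of a family of tensors. These give \'etale tensors on the dual Tate modules $T_p\sG_y^*$ in characteristic zero, and Frobenius-invariant tensors on the contravariant Dieudonn\'e crystal over $\sS_\kappa$. The two families correspond under the crystalline comparison isomorphism. At geometric points there are isomorphisms $T_p\sG_y^*\cong\Lambda$ and $\bbD(\sG_x)\cong\Lambda_W$ respecting the tensors. For $x\in\sS(k)$, Frobenius becomes $b\sigma$ with $b\in G(W)p^\upsilon G(W)$.

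The classes $[b]$ define the Newton strata $\sS^{[b]}\subset\sS_k$. By \cite[Theorem 3.6]{RR}, the Newton point can only decrease under specialization.

\subsection{The ring of cycles}
A $p$-quasi-isogeny from $x$ to $y$ is a quasi-isogeny $f:\calA_x\to\calA_y$ respecting the polarizations up to a scalar and the Siegel level structures away from $p$. Put $s(f)=x$ and $t(f)=y$. Those $f$ for which $p^Nf^{\pm1}$ are integral at $p$ form a scheme on which $s$ and $t$ are proper \cite[VII.4]{FC}. We take the union over $N$, and all cycles are finite sums with rational coefficients.

The generic fiber contains the Hecke correspondences $T_g$, for $g\in K_p\backslash G(\bbQ_p)/K_p$, which are finite \'etale under $s$ and $t$. Given a geometric point $y$ and a tensor-preserving isomorphism $T_p\sG_y^*\cong\Lambda$, the points of $T_g$ with source $y$ are quasi-isogenies $y\to y\cdot a$, indexed by $aK_p\subset K_pgK_p$. The one indexed by $a$ identifies $T_p\sG^*_{y\cdot a}$ with $a\Lambda$. Let $\sT_g$ be the flat closure of $T_g$.

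Let $\pIsog$ be the reduced closed locus whose generic fiber is $\coprod T_g$ and whose special fiber consists of the $f$ that preserve the crystalline tensors. By the comparison isomorphism it contains each $\sT_g$. It is stable under the composition map $c$, and it contains the section $\Frob$ given by the $q$-Frobenius isogenies $\calA_x\to\calA_x^{(q)}$. Lee works with the union of the $\sT_g$. Its cycles embed in ours, so our form of Theorem \ref{thm:cycles} implies the one in \cite{Lee}.

Let $\Delta$ be the diagonal of $\sS_\kappa$. On the Chow groups of $\pIsog\otimes\kappa$, and likewise over $k$, put
\[
C\cdot D=c_*\Delta^!(C\times D),
\]
where the target of $C$ is matched with the source of $D$. As for ordinary correspondences \cite[\S16.1]{Ful}, this product is associative and maps $A_i\times A_d$ to $A_i$. It is also defined with supports: if $C$ lies on $s^{-1}(V)$ for a closed set $V$, so does $C\cdot D$.

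The ring $\bbQ[\pIsog\otimes\kappa]$ is $A_d(\pIsog\otimes\kappa)$. By Lemma \ref{lem:dim} below, it has the $d$-dimensional irreducible components as a basis. Define $h(1_{K_pgK_p})$ to be the cycle of $\sT_g\otimes\kappa$, with multiplicities. Specialization commutes with Gysin maps and proper pushforward \cite[\S20.3]{Ful}, so $h$ is a ring homomorphism.

\begin{lemma}[{cf.\ \cite{Kos}}]\label{lem:central}
The element $\Frob$ is central in $\bbQ[\pIsog\otimes\kappa]$.
\end{lemma}

\begin{proof}
Write $I=\pIsog\otimes\kappa$. The projection $a:\Frob\times_{t,\sS,s}I\to I$ is finite, flat and radicial of degree $q^d$. Define $e$ in the other direction by $e(f)=(\Frob_{s(f)},f^{(q)})$. Then $ae$ is the $q$-Frobenius of $I$. For a $d$-cycle $C$ we get $a_*e_*C=q^dC=a_*a^*C$, so $e_*C=a^*C$. Since $f^{(q)}\circ\Frob=\Frob\circ f$, applying $c_*$ gives $C\cdot\Frob=\Frob\cdot C$.
\end{proof}

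\subsection{Rapoport--Zink spaces}\label{ss:RZ}
Fix $x\in\sS(k)$. For a $W$-algebra $R$ in which $p$ is nilpotent, let $\RZ(R)$ be the set of $y\in\sS(R)$ together with a $p$-quasi-isogeny from $x$ to $y$ over $R/p$ that preserves the crystalline tensors at geometric points. Thus $\RZ^\red=s^{-1}(x)^\red$, and $\bbQ[\pIsog\otimes\kappa]$ acts on its Chow groups from the right.

A \emph{framing} is a tensor-preserving isomorphism $\bbD(\sG_x)[1/p]\cong(\Lambda_L,b\sigma)$. The group $J_b(\bbQ_p)$ acts on framings. Let $\Fl$ be the variety of $G$-conjugates of the weight one space of $\mu^{-1}$ in $\Lambda_L$. Having chosen a framing, we use the following facts.

\begin{enumerate}[(R1)]
\item $\RZ$ is a formal scheme, locally formally of finite type over $W$. The map $\RZ\to\sS_W$ induces isomorphisms of complete local rings at $k$-points. The irreducible components of $\RZ^\red$ are projective \cite[Theorem A and \S3.2]{HP}, \cite[Proposition 2.32]{RZ}.
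\item Sending $y$ to the coset $g$ with $\bbD(\sG_y)=g\Lambda_W$ identifies the perfection of $\RZ^\red$ with $X_\upsilon(b)$ \cite[Theorem A]{HP}, \cite[\S3.2]{Zhu}.
\item The Hodge filtration defines an \'etale map $\pi:\RZ^\rig\to\Fl^\rig$ \cite[\S7]{Kim}.
\item Suppose a lift to $W$ of the Hodge filtration of a $k$-point is induced by a cocharacter fixing the tensors. Then the corresponding Grothendieck--Messing lift comes from a point of $\RZ(W)$ \cite[\S1.5 and the proof of Proposition 2.3.5]{Kis10}.
\end{enumerate}

Since $\sS$ is defined over $O_{E_v}$, the base change of $\RZ$ along $\sigma^n$ is the Rapoport--Zink space of $x^{(q)}$. Precomposing with $\calA_x\to\calA_x^{(q)}$ identifies it with $\RZ$. This gives the Weil descent datum, a $\sigma^n$-semilinear automorphism $\Phi$ of $\RZ$. It acts on lattices and filtrations by $(b\sigma)^n$. Because Frobenius commutes with quasi-isogenies, postcomposition with $\Frob$ on $\RZ^\red$ is the relative $q$-Frobenius of $\RZ^\red$ followed by this identification. So for an integral closed subscheme $Y\subset\RZ^\red$,
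\begin{equation}\label{eq:frob}
[Y]\cdot\Frob=q^{\dim Y}[\Phi Y].
\end{equation}

\subsection{Dimensions}
Let $\nu_b$ be the dominant Newton point of $b$. By \cite[Theorem 3.1]{Zhu} and, for nonempty strata, \cite{Ham},
\[
\dim X_\upsilon(b)=\langle\rho,\mu-\nu_b\rangle-\tfrac12\defect(b),\qquad
\dim\sS^{[b]}=\langle\rho,\mu+\nu_b\rangle-\tfrac12\defect(b).
\]
The following consequence was observed in \cite{Lee}.

\begin{lemma}\label{lem:dim}
Let $C\subset\pIsog\otimes k$ be closed and irreducible, with generic point over $\sS^{[b]}$. Then $\dim C\le d$. If equality holds, then $[b]$ is unramified and $\dim s(C)=d-\dim X_\upsilon(b)$.
\end{lemma}

\begin{proof}
By (R2), $\dim C\le\dim s(C)+\dim X_\upsilon(b)\le\dim\sS^{[b]}+\dim X_\upsilon(b)=d-\defect(b)$.
\end{proof}

\section{Hecke Correspondences}\label{sec:hecke}

In this section the class of $x$ is unramified. We choose a framing with $b=p^\tau$ as in Lemma \ref{lem:unr}, and use the notation of Section \ref{sec:adlv}. Put $r=\dim\RZ^\red$. Since $\rho$ is $\sigma$-invariant,
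\begin{equation}\label{eq:r}
r=\langle\rho,\mu-\lambda(\nu)\rangle\qquad\text{for all }\nu\in\calN .
\end{equation}

\subsection{Intersection numbers}
Let $\calF$ be a coherent sheaf on $\RZ$ whose generic fiber is supported in codimension at least $r$. Write $[\calF^\rig]$ for its cycle of codimension $r$ on $\RZ^\rig$. For an integral closed subscheme $Y\subset\RZ^\red$ put
\[
(\calF,Y)=\chi\bigl(\RZ,\calF\otimes^{\mathbf L}\calO_Y\bigr).
\]
This is finite by (R1), and we extend it linearly to cycles.

Let $\mathfrak T_g=\RZ\times_{\sS,s}\sT_g$. Projection and composition of quasi-isogenies give two maps $s,t:\mathfrak T_g\to\RZ$. They are base changes of the maps $s,t$ on $\sT_g$. So they are proper, and finite \'etale on generic fibers, where $\pi s=\pi t$.

\begin{lemma}\label{lem:int}
Let $\calF$ be as above and let $\dim Y=r$.
\begin{enumerate}
\item The number $(\calF,Y)$ depends only on $[\calF^\rig]$, and does so linearly.
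\item Let $\calE\subset\RZ$ be a $W$-flat closed formal subscheme of pure codimension $r$ that meets $Y$ in exactly one point. Then $(\calO_\calE,Y)>0$.
\item We have $\bigl(\calF,Y\cdot h(1_{K_pgK_p})\bigr)=(s_*t^*\calF,Y)$.
\end{enumerate}
\end{lemma}

These are specialization, positivity of an isolated intersection, and the projection formula. Appendix \ref{app} proves them for our formal scheme.

\subsection{Eisenstein cycles}
Let $\nu\in\calN$ and $\lambda=\lambda(\nu)$. Let $z_\lambda\in\Fl$ be the weight one space of $\sigma^{-1}\lambda$, and let $\Fl_\lambda=U^-z_\lambda$ be its Schubert cell. By the Bruhat decomposition, $\Fl_\lambda$ is the set of $z\in\Fl$ whose associated graded for the flag $\Lambda_{\le\bullet}$ is $z_\lambda$. Its codimension is the number of positive roots with $\langle\alpha,\lambda\rangle=-1$, which is $\langle\rho,\mu-\lambda\rangle=r$.

The subspace $z_\lambda$ lifts the Hodge filtration of the Dieudonn\'e module $p^\nu\Lambda_W$. By (R4) it gives a point $x_\nu\in\RZ(W)$ lifting $p^\nu$. The lattice, Frobenius and filtration all respect the grading of $\Lambda$. So the $p$-divisible group of $x_\nu$ is a product $\sG_\nu=\prod_i\sG_{\nu,i}$. Put $\sG_{\nu,\le i}=\prod_{j\le i}\sG_{\nu,j}$. By rigidity, each $y\in\RZ(R)$ comes with a quasi-isogeny $\sG_y\dashrightarrow\sG_\nu$ over $R$.

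\begin{definition}
Let $\calZ_\nu$ classify points $y$ of $\RZ$ together with, for each $i$, a $p$-divisible group $\sH_i$ and a quasi-isogeny $\sG_{\nu,\le i}\dashrightarrow\sH_i$ of height zero, such that the induced maps
\[
\sG_y\dashrightarrow\sH_i\qquad\text{and}\qquad\sG_{\nu,i}\dashrightarrow\sH_i
\]
are homomorphisms.
\end{definition}

The map $\calZ_\nu\to\RZ$ is representable and proper. Indeed, given $y\in\RZ(R)$, choose $N$ so that $p^N$ times $\sG_\nu\dashrightarrow\sG_y$ is a homomorphism. Then $p^N$ times $\sG_{\nu,\le i}\dashrightarrow\sH_i$ is an isogeny of fixed degree. Such isogenies are parametrized by a projective scheme, and the two conditions are closed \cite[Proposition 2.9 and 2.22]{RZ}.

Let $\calE_\nu\subset\RZ$ be the closed formal subscheme obtained from the image of $\calZ_\nu$ by killing $p$-torsion and nilpotents. It is flat over $W$, its generic fiber is the reduced image of $\calZ_\nu^\rig$, and its $k$-points lift to $\calZ_\nu$. It contains $x_\nu$, as we see by taking $\sH_i=\sG_{\nu,\le i}$.

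The operator $(b\sigma)^n$ preserves the grading of $\Lambda_L$. By transport of structure,
\begin{equation}\label{eq:weil}
\Phi(\calE_\nu)=\calE_{\Phi\nu},\qquad\text{where }\ \Phi\nu=\nu+\sum_{j=0}^{n-1}\sigma^j\lambda(\nu).
\end{equation}
Note that $\lambda(\Phi\nu)=\sigma^n\lambda(\nu)$.

\begin{lemma}\label{lem:support}
Every $g\in\calE_\nu(k)$ other than $p^\nu$ satisfies $\theta(g)<\theta(p^\nu)$.
\end{lemma}

\begin{proof}
Lift $g$ to $\calZ_\nu(k)$. Put $M=g\Lambda_W$ and $M_i=\bbD(\sH_i)\subset\Lambda_{\le i}\otimes L$. The definition says that
\[
\ind M_i=\langle\chi_i,\nu\rangle,\qquad M_i\subset M,\qquad\pr_iM_i\subset p^\nu\Lambda_W .
\]
In particular $M_i\subset\pr_{\le i}M$, so $\theta(g)\le\theta(p^\nu)$. Suppose equality holds. Then $\pr_{\le i}M=M_i\subset M$ for all $i$. Hence $M=\bigoplus_i\pr_iM_i\subset p^\nu\Lambda_W$. The case $i=l$ shows that these two lattices have the same index, so $g=p^\nu$.
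\end{proof}

\begin{lemma}\label{lem:generic}
Let $\nu\in\calN$ and $\lambda=\lambda(\nu)$.
\begin{enumerate}
\item $\calE_\nu^\rig$ is a union of connected components of the smooth space $\pi^{-1}(\Fl_\lambda)$. In particular, $\calE_\nu$ has pure codimension $r$.
\item Let $y\in\pi^{-1}(\Fl_\lambda)$. There is a tensor-preserving isomorphism $T_p\sG_y^*\cong\Lambda$ such that, for all $u\in U^-(\bbQ_p)$ and $\delta\in X_*(T)^\sigma$,
\[
y\cdot up^\delta\in\calE_\nu^\rig\iff y\in\calE_{\nu-\delta}^\rig .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
We work with points over a finite extension $L'/L$, enlarged when necessary.

(1) Let $(y,(\sH_i))\in\calZ_\nu(O_{L'})$. The two homomorphisms induce the inclusion $\Lambda_{\le i}\otimes L\to\Lambda_L$ and the projection $\Lambda_{\le i}\otimes L\to\Lambda_i\otimes L$. These are morphisms of weakly admissible filtered isocrystals, so they are strict. Hence the filtration of $\sH_i$ is $\pi(y)\cap(\Lambda_{\le i}\otimes L')$, and $\gr\pi(y)=z_\lambda$. Thus $\pi(y)\in\Fl_\lambda$.

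Now let $y'\in\pi^{-1}(\Fl_\lambda)(L')$ be close to $y$, so in particular $y'\equiv y\bmod p$. The subspace $z\cap(\Lambda_{\le i}\otimes L')$ has constant dimension for $z\in\Fl_\lambda$, and so varies continuously. Therefore $\pi(y')$ cuts out a direct summand of $\bbD(\sH_i)(O_{L'})$ congruent modulo $p$ to the Hodge filtration. By Grothendieck--Messing theory it defines a lift $\sH_i'$ of $\sH_i\bmod p$. The two homomorphisms modulo $p$ respect the new filtrations, so they lift as well. Hence $y'\in\calE_\nu^\rig$. By (R3) the space $\pi^{-1}(\Fl_\lambda)$ is smooth, so these $y'$ are Zariski dense in the connected component of $y$. The closed analytic set $\calE_\nu^\rig$ therefore contains that component.

(2) Put $V=T_p\sG_y^*[1/p]$. The flag $\Lambda_{\le\bullet}$ exhibits the filtered isocrystal of $y$ as a successive extension of those of the $\sG_{\nu,i}$. So $V$ has a Galois-stable flag $V_{\le\bullet}$ with $\gr V=T_p\sG_\nu^*[1/p]$.

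Choose a tensor-preserving isomorphism $T_p\sG_y^*\cong\Lambda$. By the comparison isomorphism, $V_{\le\bullet}$ is conjugate to $\Lambda_{\le\bullet}$ under $G(B_{\mathrm{cris}})$, so it defines a $\bbQ_p$-point of $G/B^-$. Since $K_p$ is transitive on these points, we may arrange that the two flags agree. Our isomorphism then differs from the comparison isomorphism by an element of $B^-(B_{\mathrm{cris}})$, which acts on the graded pieces through the commutative group $T$. Thus the automorphism $p^\delta$ of the graded filtered isocrystal acts on $\gr V=\gr\Lambda[1/p]$ as $p^\delta$. This automorphism carries the Dieudonn\'e lattice of $\sG_{\nu-\delta}$ to that of $\sG_\nu$. Therefore
\begin{equation}\label{eq:shift}
T_p\sG_\nu^*=p^\delta\,T_p\sG_{\nu-\delta}^*\quad\text{in }\gr V .
\end{equation}

By Tate \cite[Theorem 4 and Proposition 12]{Tat} and Cartier duality, every lattice in $V_{\le i}$ comes from a $p$-divisible group over a finite extension, and homomorphisms can be read off from lattices. So $y\cdot a$ lies in $\calE_\nu^\rig$ if and only if there are lattices $N_i\subset V_{\le i}$ such that
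\begin{enumerate}[(i)]
\item $N_i\subset a\Lambda$;
\item the image of $N_i$ in $\gr_iV$ lies in $T_p\sG_{\nu,i}^*$;
\item the Dieudonn\'e lattice corresponding to $N_i$ has index $\langle\chi_i,\nu\rangle$.
\end{enumerate}
The height of a quasi-isogeny can be computed on either fiber. So replacing $N_i$ by $up^\delta N_i$ adds $\langle\chi_i,\delta\rangle$ to the index in (iii). With \eqref{eq:shift}, this shows that $up^\delta$ carries the solutions for $(1,\nu-\delta)$ bijectively to those for $(up^\delta,\nu)$.
\end{proof}

\subsection{The action on irreducible components}
For an $r$-cycle $Z$ on $\RZ^\red$, define a function on $\calN$ by
\[
\varepsilon_Z(\nu)=(\calO_{\calE_\nu},Z).
\]

\begin{proposition}\label{prop:equivariant}
For $f\in\calH$ we have
\[
\varepsilon_{Z\cdot h(f)}(\nu)=\sum_\delta c_f(\delta)\,\varepsilon_Z(\nu-\delta),\qquad
\varepsilon_{Z\cdot\Frob}(\nu)=q^r\varepsilon_Z(\Phi^{-1}\nu).
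\]
\end{proposition}

\begin{proof}
Take $f=1_{K_pgK_p}$ and $\calF=s_*t^*\calO_{\calE_\nu}$. On generic fibers $s$ and $t$ are finite \'etale and $\pi s=\pi t$. So by Lemma \ref{lem:generic}(1), $\calF^\rig$ is a vector bundle on a union of connected components of $\pi^{-1}(\Fl_\lambda)$. Its rank at $y$ is the number of cosets $aK_p\subset K_pgK_p$ with $y\cdot a\in\calE_\nu^\rig$. Represent each coset by an element $up^\delta$. Lemma \ref{lem:generic}(2) gives
\[
[\calF^\rig]=\sum_\delta c_f(\delta)\,[\calE_{\nu-\delta}^\rig].
\]
The first formula follows from Lemma \ref{lem:int}(1) and (3). The second follows from \eqref{eq:frob} and \eqref{eq:weil}.
\end{proof}

\begin{proposition}\label{prop:detect}
If $Z\ne0$, then $\varepsilon_Z\ne0$ for some choice of framing with the same $b$.
\end{proposition}

\begin{proof}
Write $Z=\sum n_jY_j$ with the $Y_j$ distinct and all $n_j\ne0$. Take $u$ and $\nu$ from Proposition \ref{prop:extremal}, and change the framing by $u$. Now $\theta\ge\theta(p^\nu)$ on the support of $Z$, and only one component, say $Y_1$, contains $p^\nu$. By Lemma \ref{lem:support}, $\calE_\nu$ meets $Y_1$ exactly at $p^\nu$ and misses the other components. Hence $\varepsilon_Z(\nu)=n_1(\calO_{\calE_\nu},Y_1)$, which is nonzero by Lemma \ref{lem:int}(2).
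\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:local}]
Let $\bbQ[X_*(T)^\sigma][x]$ act on functions on $\calN$ by the commuting operators
\[
(e^\delta\varepsilon)(\nu)=\varepsilon(\nu-\delta),\qquad(x\varepsilon)(\nu)=q^r\varepsilon(\Phi^{-1}\nu).
\]
Let $Z$ be an $r$-cycle and $Z'=Z\cdot H_{[b]}(\Frob)$. By Proposition \ref{prop:equivariant}, $\varepsilon_{Z'}=\Sat(H_{[b]})\,\varepsilon_Z$.

Partition $\calN$ according to the $\sigma^n$-orbit of $\lambda(\nu)$. Each part is stable under $\Phi$ and under translation by $X_*(T)^\sigma$. On the part belonging to the orbit of $\lambda$, formula \eqref{eq:weil} gives $\Phi^m\nu=\nu+\tilde\lambda$. So $x^m-q^{mr}e^{\tilde\lambda}$ kills all functions on that part. Since $p^\lambda\in[b]$, this polynomial divides $\Sat(H_{[b]})$ by \eqref{eq:factor} and \eqref{eq:r}. Hence $\varepsilon_{Z'}=0$. This holds for every framing, so $Z'=0$ by Proposition \ref{prop:detect}.
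\end{proof}

\section{Proof of Main Theorem}\label{sec:proof}

\subsection{Key vanishing result}

\begin{proposition}\label{prop:descend}
Let $C$ be a $d$-dimensional irreducible component of $\pIsog\otimes k$ with generic point over $\sS^{[b]}$. Then $C\cdot H_{[b]}(\Frob)$ is supported over $V=s(C)$, and none of its components has generic point over $\sS^{[b]}$.
\end{proposition}

\begin{proof}
Write $C\cdot H_{[b]}(\Frob)=\sum n_jC_j$, with the $C_j$ distinct and all $n_j\ne0$. By the definition of the product, $s(C_j)\subset V$. By Lemma \ref{lem:dim}, $[b]$ is unramified and $\dim V=d-r$, where $r=\dim X_\upsilon(b)$. By the same lemma, any $C_j$ with generic point over $\sS^{[b]}$ dominates $V$. We show that no $C_j$ does.

Choose a general $k$-point $x$ of $V$. It lies in $\sS^{[b]}$, and $V$ is smooth at $x$. The $C_j$ that do not dominate $V$ have empty fiber over $x$. The others are flat over $V$ near $x$, and their fibers $C_{j,x}$ are nonempty of pure dimension $r$, with no components in common. Let $x^!$ be the Gysin map of $x\to V$. It commutes with $\Delta^!$ and $c_*$ \cite[Theorems 6.2 and 6.4]{Ful}, so
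\[
\sum_jn_j[C_{j,x}]=x^!\bigl(C\cdot H_{[b]}(\Frob)\bigr)=(x^!C)\cdot H_{[b]}(\Frob)\quad\text{in }A_r(s^{-1}(x)).
\]
The right side is zero by Theorem \ref{thm:local}. Since $\dim s^{-1}(x)=r$, this is an equality of cycles. No cancellation is possible on the left, so every $C_{j,x}$ is empty.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cycles}]
Centrality is Lemma \ref{lem:central}. It implies that $P\mapsto P(\Frob)$ is a ring homomorphism on $\calH[x]$. The vanishing of a cycle can be checked over $k$.

List $B(G,\upsilon)$ as $[b_1],\dots,[b_N]$, with larger Newton points first. Then $\sS_j=\bigcup_{i\ge j}\sS^{[b_i]}$ is closed. By Proposition \ref{prop:descend}, multiplication by $H_{[b_j]}(\Frob)$ sends $d$-cycles supported over $\sS_j$ to $d$-cycles supported over $\sS_{j+1}$. Start from the unit element and take $j=1,\dots,N$ in turn. By Lemma \ref{lem:factor}, $H_{G,X}(\Frob)$ is supported over $\sS_{N+1}=\emptyset$.
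\end{proof}

\subsection{Passage to cohomology}
This step is the usual one. By \cite{MP}, $\sS$ has a smooth proper compactification whose boundary is a relative normal crossings divisor. Hence there is a $\mathrm{Gal}(\bar E_v/E_v)$-equivariant specialization isomorphism
\[
H^i_{\text{\'et}}(\Sh_K(G,X)_{\bar E},\bbQ_\ell)\cong H^i_{\text{\'et}}(\sS_k,\bbQ_\ell);
\]
see also \cite{LS}. A $d$-cycle on $\pIsog\otimes\kappa$ is proper over both factors, so it acts on the right side by $s_*t^*$. This action is compatible with products and with specialization. Thus $h(f)$ acts as the Hecke operator $f$, and $\Frob$ acts as the geometric Frobenius. Theorem \ref{thm:main} now follows from Theorem \ref{thm:cycles}. The same argument applies to cohomology with compact support. \qed

\appendix
\section{Intersection numbers on $\RZ$}\label{app}

We prove Lemma \ref{lem:int} by deformation to the normal cone, which replaces the formal scheme by a vector bundle over $Y$. We use twice the following fact \cite[Lemma A.2.7]{Ful}: if $a$ is a nonzerodivisor on a finite module $M$, then the cycle of $M/aM$ is the intersection of the cycle of $M$ with the divisor of $a$.

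\subsection{Proof of (1) and (2)}
We allow $\dim Y\le r$, and work on a quasi-compact open neighborhood of $Y$. If $p\calF=0$, the two cohomology sheaves of $\calF\otimes_W^{\mathbf L}k$ are both $\calF$, so $(\calF,Y)=0$. The same then holds for all $p$-power torsion sheaves, and we may assume that $\calF$ is $W$-flat.

On an open $\operatorname{Spf}R\subset\RZ$, the closed points of $\operatorname{Spec}R[1/p]$ are the points of the generic fiber, with the same complete local rings \cite[Lemma 7.1.9]{dJ}. Apply the fact above with $a=p$. It shows that $\calF/p$ is supported in codimension at least $r$ in $\operatorname{Spec}R/p$, and that its cycle of codimension $r$ depends linearly on $[\calF^\rig]$.

Let $\calG$ be the pullback of $\calF/p$ to $Y\times_k\RZ_k$. The graph $\Gamma$ of $Y\to\RZ_k$ is regularly embedded. Let $\mathcal I$ be its ideal, and $N\to Y$ its normal bundle, of rank $d$, with zero section $o$. Then $\gr_{\mathcal I}\calG$ is a coherent sheaf on the scheme $N$. It is the quotient of the Rees module $\bigoplus_{j\in\bbZ}\mathcal I^j\calG\,u^{-j}$ by the nonzerodivisor $u$. Apply the fact above with $a=u$. The sheaf $\gr_{\mathcal I}\calG$ has support of dimension at most $\dim Y+d-r\le d$, and its $d$-cycle depends linearly on $[\calF^\rig]$.

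The spectrum of the Rees algebra contains $\Gamma\times\operatorname{Spec}k[u]$ as a regularly embedded subscheme. The Tor sheaves of the Rees module with this subscheme glue to coherent sheaves on $Y\times\mathbb A^1$. Comparing their Euler characteristics at $u=1$ and $u=0$ gives the second equality in
\begin{equation}\label{eq:cone}
(\calF,Y)=\chi(\calG\otimes^{\mathbf L}\calO_\Gamma)=\chi(Y,\mathbf Lo^*\gr_{\mathcal I}\calG)=\deg o^*[\gr_{\mathcal I}\calG]_d .
\end{equation}
The last equality is Riemann--Roch \cite[Theorem 18.3]{Ful}. The terms of dimension less than $d$ disappear because $o^*$ lowers dimension by $d$. This proves (1). It also proves that
\begin{equation}\label{eq:small}
(\calF,Y)=0\qquad\text{if }\dim Y<r .
\end{equation}

In (2), the support of $\calG$ meets $\Gamma$ in one point and has dimension $d$ there. So $\gr_{\mathcal I}\calG$ is supported on one fiber of $N$ and has dimension $d$. Its cycle is a positive multiple of that fiber, and \eqref{eq:cone} is positive.

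\subsection{Proof of (3)}
Let $Y'=Y\times_{\sS,s}\sT_g$, a proper $k$-scheme, and put
\[
\xi=\sum_i(-1)^i[\mathcal Tor_i^{\calO_{\sS_k}}(\calO_Y,\calO_{\sT_g\otimes k})]
\]
in its Grothendieck group of coherent sheaves. Apply the argument for \eqref{eq:cone} to the diagonal of $\sS_k$ and the scheme $Y\times(\sT_g\otimes k)$. It shows that, with rational coefficients, $\xi$ is the class of the $r$-cycle $\Delta^!(Y\times[\sT_g\otimes k])$ plus classes of smaller dimension. By \eqref{eq:small},
\[
\bigl(\calF,Y\cdot h(1_{K_pgK_p})\bigr)=\chi(\calF\otimes^{\mathbf L}\mathbf Rt_*\xi).
\]
Since $\sT_g$ is flat over $O_{E_v}$ and $\RZ\to\sS_W$ is flat, $\xi$ is also the class of $\mathbf Ls^*\calO_Y$ on $\mathfrak T_g$. The projection formula gives
\[
\chi(\calF\otimes^{\mathbf L}\mathbf Rt_*\xi)
=\chi(\mathbf Lt^*\calF\otimes^{\mathbf L}\mathbf Ls^*\calO_Y)
=\chi(\mathbf Rs_*\mathbf Lt^*\calF\otimes^{\mathbf L}\calO_Y).
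\]
The cohomology sheaves of $\mathbf Rs_*\mathbf Lt^*\calF$ are coherent, because $s$ is proper. On generic fibers $s$ and $t$ are finite \'etale, so this complex agrees with $s_*t^*\calF$ up to $p$-power torsion. Torsion sheaves contribute zero, and (3) follows. \qed

\end{document}
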